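\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{main}{Theorem}
\newtheorem{maincor}[main]{Corollary}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\HP}{\mathbb{H}\mathrm{P}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\title[Euler characteristics in symmetry rank five]{The Euler characteristic of positively curved manifolds with symmetry rank five}
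\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20 (Primary), 57S15, 55N91 (Secondary)}
\keywords{positive curvature, torus action, Euler characteristic, Killing field}

\begin{document}

\begin{abstract}
We show that a closed, orientable, even-dimensional manifold $M^n$ with positive sectional curvature and symmetry rank at least five has the Euler characteristic of $\s^n$, $\CP^{n/2}$, or $\HP^{n/4}$. In particular, the sharp bound $\chi(M)\le \frac n2+1$ holds. Nothing is assumed about the cohomology of $M$, and the classification is false in rank four. The geometric tool is a connectedness theorem for the locus where the orbits of a torus agree with those of a subtorus of codimension one.
\end{abstract}

\maketitle

\section*{Introduction}

Above dimension $24$, the only closed, simply connected manifolds known to carry positive sectional curvature are the rank one symmetric spaces. Grove's symmetry program asks how much symmetry forces a positively curved manifold to resemble one of them. We study this question for the Euler characteristic. Symmetry is measured by the \emph{symmetry rank}, the largest dimension of a torus that acts effectively and isometrically.

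If the symmetry rank of $M^n$ is a large enough fraction of $n$, then $\chi(M)$ can be read off from the classifications of Grove--Searle \cite{GS} and Wilking \cite{Wi}. Amann and Kennard \cite{AK} proved that symmetry rank at least $\log_{4/3}n$ implies
\[\chi(M)<2^{3(\log_2 n)^2},\]
and that symmetry rank at least $\delta n$ implies $\chi(M)<c(\delta)\,n\log_2 n$. Our main result replaces both symmetry assumptions by a constant, and both estimates by the exact list of values.

\begin{main}\label{A}
Let $M^n$ be a closed, connected, orientable Riemannian manifold of even dimension with positive sectional curvature. If the symmetry rank of $M$ is at least five, then
\[\chi(M)\in\Big\{\,2,\ \frac n4+1,\ \frac n2+1\,\Big\}.\]
Without the assumption of orientability, one still has $\chi(M)\le \frac n2+1$.
\end{main}

The three values are attained by $\s^n$, $\HP^{n/4}$, and $\CP^{n/2}$. The rank in the classification is optimal as well. The Cayley plane and Wallach's flag manifold $\mathrm{F}_4/\mathrm{Spin}(8)$ (see \cite{Wa}) are positively curved with symmetry rank four. They have $(n,\chi)=(16,3)$ and $(24,6)$, and the second pair belongs to no rank one symmetric space.

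The closest earlier results in constant rank begin with Kennard, Wiemeler, and Wilking \cite{KWW}. They computed the rational cohomology of each fixed-point component of an isometric $T^5$--action and deduced $\chi(M)>0$. Nienhaus \cite{Ni} lowered the rank to four, and Nienhaus and Wulle \cite{NW} lowered it to three. These theorems, on which we rely, do not limit the number of fixed-point components, so they give no upper bound for $\chi(M)$. If one assumes in addition that all odd Betti numbers of $M$ vanish, then the rational cohomology of $M$ is known in rank seven \cite{KWW} and in rank six \cite{Ni}. There are also computations in logarithmic rank when $b_4(M)=0$ (see \cite{AK2}) and in small dimensions (see, for example, \cite{De,KW}).

The vanishing of the odd Betti numbers guarantees that the fixed points are linked to one another by orbits of small dimension. Without it, this link is missing, as Krishnan and Wiemeler point out in \cite[Section 2]{KW}. Our second result obtains the link from the curvature.

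\begin{main}\label{B}
Let a torus $T$ of dimension at least three act effectively and isometrically on a closed, connected manifold $M$ with positive sectional curvature. For every subtorus $K\subseteq T$ of codimension one, the set
\[\{p\in M \mid T\cdot p=K\cdot p\}\]
is connected.
\end{main}

Equivalently, the circle $T/K$ acts on $M/K$ with connected fixed-point set. This fails for $\dim T=2$, as the Hopf circle in the standard $T^2$--action on $\s^3$ shows. The proof develops the use of the length of a Killing field by Berger \cite{Be} (see also Sugahara \cite{Su}), and the statement is reminiscent of the Fulton--Lazarsfeld theorem on degeneracy loci \cite{FL}. It matters for us that $K$ need not be generic.

Theorem \ref{A} also sharpens the stable Hopf conjecture with symmetry of \cite[Corollary C]{AK}.

\begin{maincor}\label{C}
Let $M^n$ be orientable and as in Theorem \ref{A}. If $M$ is a product of $k$ copies of a manifold $N$, then $k\le\log_2\left(\frac n2+1\right)$. If $M$ is a connected sum of $k$ copies of a manifold $N$ with $\chi(N)\neq2$, then $k\le\frac n2-1$.
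\end{maincor}

We now outline the argument. Section \ref{Prelim} collects known results. In Section \ref{Tools} we apply Theorem \ref{B} twice. A special choice of $K$ removes, in our situation, the exceptional case $\s^2\times\HP^k$ left open in \cite{NW}. An arbitrary choice of $K$ then leads to an additivity formula, which shows that $\chi(M)-1$ divides $n/2$. In Section \ref{ProofA} we prove that the quotient is $1$ or $2$ unless $\chi(M)=2$. Section \ref{ProofB} proves Theorem \ref{B} and is independent of the others. Section \ref{ProofC} contains the proof of Corollary \ref{C} and remarks on smaller ranks.

Several ideas in Sections \ref{Tools} and \ref{ProofA} come from earlier work. Recording how pairs of fixed points are joined by fixed-point sets of subtori follows Hsiang--Su \cite{HS}, Goertsches--Wiemeler \cite{GW}, and \cite{KWW}. Real projective combinatorics was applied to weights in \cite{Ni,NW}, and the sum of the squares of the weights plays a central role in \cite{NW}. The configurations in Section \ref{ProofA} are relatives of the multinets studied in \cite{PY}.

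\section{Preliminaries}\label{Prelim}

In Sections \ref{Prelim}--\ref{ProofA}, $M$ is a closed, connected, oriented, positively curved manifold of even dimension, and $T$ is a torus acting effectively and isometrically on $M$. Cohomology has rational coefficients. We call a manifold \emph{standard} if its cohomology ring is that of a point, a sphere, a complex projective space, or a quaternionic projective space.

\begin{theo}[Berger \cite{Be}; {\cite[Section 1]{KWW}}]\label{Berger}
For every closed subgroup $H\subseteq T$, each component of $M^H$ is a closed, orientable, $T$--invariant, totally geodesic submanifold of even dimension, and it contains a fixed point of $T$.
\end{theo}

\begin{theo}[Wilking {\cite[Theorem 2.1]{Wi}}]\label{Wilking}
Let $N_1$ and $N_2$ be closed, totally geodesic submanifolds of a closed, positively curved manifold $N$, with $\dim N_1\le\dim N_2$. Then the inclusion $N_1\cap N_2\to N_1$ is $(\dim N_1+\dim N_2-\dim N)$--connected.
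\end{theo}

\begin{theo}\label{fix}
Let $F$ be a fixed-point component of an effective, isometric $T^d$--action on a closed, oriented, positively curved manifold.
\begin{enumerate}
\item \textup{(Nienhaus \cite{Ni})} If $d=4$, then $F$ is standard.
\item \textup{(Nienhaus--Wulle \cite[Theorem B]{NW})} If $d=3$, then $F$ is standard or has the cohomology ring of $\s^2\times\HP^k$ for some $k\ge1$.
\end{enumerate}
\end{theo}

\begin{theo}[Sylvester--Gallai, see \cite{AZ}]\label{SG}
If finitely many lines through the origin span a real vector space of dimension at least three, then some two-dimensional subspace contains exactly two of them.
\end{theo}

We also use the basic facts on localization (see \cite{AP,AB}). Let $P$ be a closed $T$--manifold. Then $\chi(P)=\chi(P^T)$. If $H^{\mathrm{odd}}(P)=0$, then any lift of a basis of $H^*(P)$ is a basis of $H_T^*(P)$ over the polynomial ring $H^*(BT)$, and such lifts exist. In this case $H^*_T(P)\to H^*_T(P^T)$ is injective, and it becomes an isomorphism over the fraction field of $H^*(BT)$. The restriction of a class $v$ to a fixed point $a$ is denoted by $v|_a\in H^*(BT)$.

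Let $\Lambda\subseteq\ft^*$ be the character lattice of $T$, and set $\Lambda_\Q=\Lambda\otimes\Q=H^2(BT)$. \emph{Lines} and \emph{planes} are linear subspaces of $\Lambda_\Q$ of dimension one and two. For each line $\ell$, fix a generator $\alpha_\ell$ of $\Lambda\cap\ell$. Given a subgroup $L\subseteq\Lambda$, let $M(L)$ be the fixed-point set of $\bigcap_{\alpha\in L}\ker\alpha$. Thus $M(0)=M^T$, $M(\Lambda)=M$, and $M(L)\cap M(L')=M(L\cap L')$. A subspace $V\subseteq\Lambda_\Q$ written in place of $L$ stands for $\Lambda\cap V$.

A \emph{face} is a component of some $M(L)$. At a fixed point $a$, the tangent space of $M(L)$ is the sum of $T_aM^T$ and the weight spaces whose weights lie in $L$. If $d_a(L)$ denotes half of its dimension, then sorting the weights into lines gives Borel's formula
\begin{equation}\label{Borel}
d_a(L)-d_a(0)=\sum_\ell\big(d_a(L\cap\ell)-d_a(0)\big).
\end{equation}

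For a face $P$, let $\Lambda_P$ be the group of characters that are trivial on the kernel of the action on $P$. It is generated by the weights of $T_aP$ at any fixed point $a\in P$, and $P$ is a component of $M(\Lambda_P)$. The \emph{rank} of $P$ is the rank of $\Lambda_P$. The kernel acts trivially on the connected manifold $P$, so
\begin{equation}\label{difference}
v|_a-v|_b\in\Lambda_P\otimes\Q\qquad\text{for all } v\in H^2_T(P)\text{ and }a,b\in P^T.
\end{equation}

\section{New tools}\label{Tools}

This section contains three propositions. The first translates Theorem \ref{B} into a statement about faces. The second determines the faces of rank at most two, and the third passes from these faces to all others.

A \emph{chain} from a fixed point $a$ to a fixed point $b$ is a finite sequence of faces such that the first contains $a$, the last contains $b$, and consecutive faces share a fixed point.

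\begin{prop}\label{chains}
Let $P$ be a face, and let $a,b\in P^T$.
\begin{enumerate}
\item If $P$ has rank at least three and $0\ne\lambda\in\Lambda_P\otimes\Q$, then there is a chain from $a$ to $b$ consisting of faces $R\subseteq P$ with $\lambda\notin\Lambda_R\otimes\Q$.
\item There is a chain from $a$ to $b$ consisting of faces $R\subseteq P$ of rank at most two.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Theorem \ref{B} to the effective quotient of $T$ acting on $P$ and to its subtorus with Lie algebra $\ker\lambda$. It says that the set of $p\in P$ such that $\lambda$ is nonzero on the isotropy algebra $\ft_p$ is connected. This set contains $P^T$ and is the union of the finitely many faces $R\subseteq P$ with $\lambda\notin\Lambda_R\otimes\Q$. Two faces that meet share a fixed point by Theorem \ref{Berger}, so (1) follows. These faces have smaller rank than $P$, so (2) follows by induction.
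\end{proof}

\begin{prop}\label{standard}
If $\dim T\ge5$, then every face of rank at most two is standard.
\end{prop}

\begin{proof}
Let $P$ be such a face and $a\in P^T$. Set $d=3$ if $P$ has rank two and $d=4$ otherwise. Choose weights $\beta_1,\dots,\beta_d$ of $T_aM$ that are linearly independent modulo $\Lambda_P\otimes\Q$. Let $P'$ be the component through $a$ of $M(L)$, where
\[L=\Lambda_P\oplus\Z\beta_1\oplus\dots\oplus\Z\beta_d.\]
The effective quotient of $T$ acting on $P'$ has character group $L$. The annihilator of $\Lambda_P$ in it is a $d$--torus, and $P$ is one of its fixed-point components. By Theorem \ref{fix}, all faces of rank at most one are standard. It remains to exclude that $P$ has rank two and the cohomology of $\s^2\times\HP^k$ with $k\ge1$.

Suppose this occurs. Let $y$ generate $H^2(P)$, and let $\bar y\in H^2_T(P)$ be its lift with $\bar y|_a=0$. Since $y^2=0$, we have $\bar y^2=\lambda\bar y+q$ with $\lambda\in H^2(BT)$ and $q\in H^4(BT)$. Restricting to $a$ gives $q=0$, so
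\begin{equation}\label{square}
\bar y^2=\lambda\bar y.
\end{equation}

Assume first that $\bar y|_b=0$ for all $b\in P^T$. As $\bar y$ restricts nontrivially to $P^T$, the class $y$ is nonzero on some component $F$ of $P^T$. A nonzero weight of $P$ at $F$ defines a face $N$ of rank one with $F\subsetneq N\subseteq P$. Then $\dim N\ge4$, and $y|_N$ is a nonzero class of degree two with square zero. This is impossible because $N$ is standard.

Hence $\bar y|_b\ne0$ for some $b\in P^T$. By \eqref{square} and \eqref{difference}, $\bar y|_b=\lambda$ is a nonzero element of $\Lambda_P\otimes\Q$. We extend \eqref{square} to a face of rank three, using the reduction of \cite{NW}. Let $\pi\colon L\to L/\Lambda_P=\Z^3$ be the projection. By Theorem \ref{SG}, among the one-dimensional subspaces of $\Q^3$ spanned by images of weights of $T_aP'$, there are two, $\ell_1$ and $\ell_2$, whose sum contains no third. Let $P_1$, $P_2$, and $P_{12}$ be the faces through $a$ defined by the preimages under $\pi$ of $\ell_1$, $\ell_2$, and $\ell_1+\ell_2$. Then $P$ is a component of $P_1\cap P_2$, and
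\[\dim P_1+\dim P_2-\dim P_{12}=\dim P\ge6.\]
Assume $\dim P_1\le\dim P_2$. By Theorem \ref{Wilking}, $P_1\cap P_2=P$ and the inclusion $P\to P_1$ is $6$--connected. The same holds for the Borel constructions, so $H^i_T(P_1)\cong H^i_T(P)$ for $i\le5$. Thus $\bar y$ extends to $P_1$ and satisfies \eqref{square} there. In particular, its value at every fixed point of $P_1$ is $0$ or $\lambda$.

The face $P_1$ has rank three. By Proposition \ref{chains}, there is a chain from $a$ to $b$ of faces $R\subseteq P_1$ with $\lambda\notin\Lambda_R\otimes\Q$. By \eqref{difference}, $\bar y$ takes only one value on the fixed points of each such $R$. Therefore $\lambda=\bar y|_b=\bar y|_a=0$, a contradiction.
\end{proof}

For the rest of this section, we assume only that every face of rank at most two is standard. Choose $\chi(F)$ distinct points in each component $F$ of $M^T$, and let $\Omega$ be the set of all chosen points. Every face $P$ contains exactly $\chi(P)$ points of $\Omega$. If $\dim P>0$, then $P$ contains a face of positive dimension and rank at most one, so $\chi(P)\ge2$. We may therefore define
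\[\mu(P)=\frac{\dim P}{2(\chi(P)-1)}.\]
If $P$ is standard, then $2\mu(P)$ is the degree of the generator of $H^*(P)$. For distinct $a,b\in\Omega$ and a subgroup $L\subseteq\Lambda$, set
\[\mu_{ab}(L)=\begin{cases}\mu(P)&\text{if $a$ and $b$ lie in the same component $P$ of $M(L)$,}\\0&\text{otherwise.}\end{cases}\]
It follows from the definitions that
\begin{equation}\label{sum}
\sum_{b\ne a}\mu_{ab}(L)=d_a(L).
\end{equation}

Let $P$ be a face containing $a$ and $b$. We define an $H^*(BT)$--linear map $\partial_{ab}\colon H^*_T(P)\to H^*(BT)$ as follows. If $a$ and $b$ lie in different components of $M^T$, then $\partial_{ab}v=v|_a-v|_b$. If they lie in the same component $F$, we fix a generator $z$ of the ring $H^*(F)$ and let $\partial_{ab}v$ be the coefficient of $z$ in $v|_F\in H^*(BT)\otimes H^*(F)$. In both cases, $\partial_{ab}$ lowers degrees by $2\mu_{ab}(0)$, commutes with restriction to smaller faces containing $a$ and $b$, and satisfies
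\begin{equation}\label{Leibniz}
\partial_{ab}1=0,\qquad \partial_{ab}(vv')=(\partial_{ab}v)\,v'|_a+v|_b\,(\partial_{ab}v').
\end{equation}
If $P$ is standard, let $u_P\in H_T^{2\mu(P)}(P)$ be a lift of a generator of $H^*(P)$.

\begin{lemma}\label{divide}
Let $N\subseteq P$ be standard faces containing $a$ and $b$. Then $\partial_{ab}u_P$ is a nonzero polynomial of degree $\mu(P)-\mu_{ab}(0)$, and
\[\mu_{ab}(0)\le\mu(N)\le\mu(P).\]
If $\Lambda_N$ lies in a line $\ell$, then $\alpha_\ell^{\mu(N)-\mu_{ab}(0)}$ divides $\partial_{ab}u_P$.
\end{lemma}

\begin{proof}
The class $u_P$ generates $H^*_T(P)$ as an algebra over $H^*(BT)$. By \eqref{Leibniz}, the image of $\partial_{ab}$ is the ideal generated by $\partial_{ab}u_P$, and by localization it is nonzero. The same holds for $N$, so $\partial_{ab}u_N$ divides $\partial_{ab}u_P$. Comparing degrees gives the inequalities. If $\Lambda_N\subseteq\ell$, then $T$ acts on $N$ through the circle $T/\ker\alpha_\ell$. We may pull $u_N$ back from the equivariant cohomology for this circle, and then $\partial_{ab}u_N$ is a nonzero rational multiple of a power of $\alpha_\ell$.
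\end{proof}

We can now show that Borel's formula holds separately for each term of \eqref{sum}.

\begin{prop}[Additivity]\label{additive}
For all distinct $a,b\in\Omega$ and all subgroups $L\subseteq\Lambda$,
\begin{equation}\label{add}
\mu_{ab}(L)=\mu_{ab}(0)+\sum_\ell\big(\mu_{ab}(L\cap\ell)-\mu_{ab}(0)\big).
\end{equation}
In particular, $\mu_{ab}(L)$ is an integer and is monotone in $L$.
\end{prop}

\begin{proof}
Write $m_{ab}(L)$ for the right-hand side. Only lines containing a weight at $a$ contribute. By Lemma \ref{divide}, the terms are non-negative integers that are monotone in $L$, so the last sentence follows from \eqref{add}.

Let $P$ be the component of $M(L)$ containing $a$. Both sides of \eqref{add} vanish if $b\notin P$, so we may assume $\dim P>0$. By \eqref{Borel} and \eqref{sum},
\begin{equation}\label{average}
\sum_{b\in\Omega\cap P,\ b\ne a}m_{ab}(L)=d_a(L)=(\chi(P)-1)\,\mu(P).
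\end{equation}

Suppose first that $L$ has rank at most two, so that $P$ is standard. Let $b\in\Omega\cap P$ with $b\neq a$. The $\alpha_\ell$ are pairwise coprime, so Lemma \ref{divide} shows that
\[\prod_\ell\alpha_\ell^{\,\mu_{ab}(L\cap\ell)-\mu_{ab}(0)}\quad\text{divides}\quad\partial_{ab}u_P.\]
Hence $m_{ab}(L)\le\mu(P)$ for every such $b$, and \eqref{average} forces equality.

Now let $L$ be arbitrary. Call distinct points $a,b\in\Omega\cap P$ \emph{adjacent} if $\mu_{ab}(L\cap\ell)>0$ for some line $\ell$. Take such $a$, $b$, and $\ell$, and let $c\in\Omega\cap P$ be a third point. Every line other than $\ell$ lies in exactly one plane $\Pi\supseteq\ell$. By the case already proved,
\[m_{ac}(L)=\mu_{ac}(L\cap\ell)+\sum_{\Pi\supseteq\ell}\big(\mu_{ac}(L\cap\Pi)-\mu_{ac}(L\cap\ell)\big).\]
The points $a$ and $b$ lie in the same component of $M(L\cap\ell)$ and of each $M(L\cap\Pi)$. The right-hand side is therefore unchanged when $a$ is replaced by $b$, so $m_{ac}(L)=m_{bc}(L)$. In other words, transposing two adjacent points preserves the function $\{a,b\}\mapsto m_{ab}(L)$ on two-element subsets of $\Omega\cap P$.

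Any two points of $\Omega$ in a face $R\subseteq P$ of rank at most two are adjacent, by \eqref{add} for the subgroup $\Lambda_R\subseteq L$. By Proposition \ref{chains}, the adjacency graph on $\Omega\cap P$ is connected. The transpositions of adjacent points thus generate the symmetric group, and $m_{ab}(L)$ is the same for all pairs in $\Omega\cap P$. By \eqref{average}, its value is $\mu(P)$.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{ProofA}

We prove the following version of Theorem \ref{A}, which also covers the fixed-point sets of all subgroups.

\begin{theo}\label{Aplus}
If $\dim T\ge5$, then every face $P$ of positive dimension satisfies
\[\sum_i b_i(P^T)=\chi(P)\in\Big\{\,2,\ \frac{\dim P}4+1,\ \frac{\dim P}2+1\,\Big\}.\]
\end{theo}

\begin{proof}[Proof of Theorem \ref{A}]
If $M$ is orientable, take $P=M$. Otherwise, a finite cover of $T$ acts isometrically and with finite kernel on the orientation cover, whose Euler characteristic is $2\chi(M)$.
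\end{proof}

By Proposition \ref{standard}, all results of Section \ref{Tools} apply. The components of $M^T$ have no odd cohomology, which gives the equality in Theorem \ref{Aplus}. By Proposition \ref{additive}, $\mu(P)$ is a positive integer with $\mu(P)\le\mu(M)$. Since also $2\le\chi(P)\le\chi(M)$, the theorem holds if $\chi(M)=2$ or $\mu(M)\le2$. For the rest of this section we therefore assume
\[\chi(M)\ge3\qquad\text{and}\qquad\mu(M)\ge3,\]
and we derive a contradiction.

The following rules hold for distinct $a,b,c\in\Omega$.
\begin{enumerate}
\item[(R1)] If $\mu_{ab}(L)>0$, then $\mu_{ac}(L)=\mu_{bc}(L)$. If two of these three numbers are positive, then all three are equal.
\item[(R2)] If two of them are positive and $L$ has rank at most two, then their common value is at most $2$.
\end{enumerate}
The first is immediate from the definition. The second holds because a standard face with Euler characteristic at least three has the cohomology of a complex or quaternionic projective space.

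Let $D_{ab}$ be the finite set of lines $\ell$ with $\mu_{ab}(\ell)>\mu_{ab}(0)$. Our first goal is to show that each $D_{ab}$ spans $\Lambda_\Q$.

\begin{lemma}\label{three}
If $\mu_{ab}(0)=0$, then $D_{ab}$ has at least three elements.
\end{lemma}

\begin{proof}
Suppose not. Let $V$ be the span of $D_{ab}$, and let $c\in\Omega$ be a third point. By additivity, $\mu_{ab}(V)=\mu(M)\ge3$, and some $\ell\in D_{ab}$ has $\mu_{ab}(\ell)\ge2$. By (R2),
\[\mu_{ac}(V)=\mu_{bc}(V)=0.\]
For a plane $\Pi\supseteq\ell$, the two rules leave two possibilities: either $\mu_{ac}(\Pi)=\mu_{bc}(\Pi)=0$, or $\mu_{ab}(\Pi)=\mu_{ac}(\Pi)=\mu_{bc}(\Pi)=2$. Since $\sum_{\Pi\supseteq\ell}\mu_{ac}(\Pi)=\mu(M)\ge3$, there are two distinct planes $\Pi,\Pi'$ of the second kind. In particular, $\mu_{ab}(\ell)=2$.

Choose $\ell'\in D_{bc}$ in $\Pi'$. It does not lie in $V$, and hence not in $\Pi$. Let $\ell_1\in D_{ac}$ be any line in $\Pi$, and note that $\ell_1\ne\ell$. By (R1), the plane $\ell_1+\ell'$ contains a line of $D_{ab}$. This line is neither $\ell$ nor $\ell'$, so it is the only other element $\ell^*$ of $D_{ab}$. Thus $\ell_1=\Pi\cap(\ell'+\ell^*)$. This shows that $\Pi$ contains exactly one line $\ell_1$ of $D_{ac}$, and so $\mu_{ac}(\ell_1)=2$. By symmetry, $\Pi$ contains a line $\ell_2\neq\ell$ with $\mu_{bc}(\ell_2)=2$. We have $\ell_1\ne\ell_2$, since otherwise (R1) and additivity would give $\mu_{ab}(\Pi)\ge4$.

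Let $P$ be the component of $M(\Pi)$ containing $a$, $b$, and $c$, and write $u=u_P$. By Lemma \ref{divide}, the quadratic polynomials
\[u|_a-u|_b,\qquad u|_c-u|_a,\qquad u|_b-u|_c\]
are nonzero multiples of $\alpha_\ell^2$, $\alpha_{\ell_1}^2$, and $\alpha_{\ell_2}^2$. They sum to zero. But the squares of three pairwise non-proportional linear forms are linearly independent.
\end{proof}

\begin{lemma}\label{span}
For all distinct $a,b\in\Omega$, the lines in $D_{ab}$ span $\Lambda_\Q$.
\end{lemma}

\begin{proof}
We use the finite subgroups of $T$ to attach a quadratic form to each pair of points. Let $\Gamma=(\Q/\Z)^2$, and let $o(\gamma)$ denote the order of $\gamma\in\Gamma$. Define
\[c_{ab}(\ell)=\sum_{\gamma\in\Gamma}\big(\mu_{ab}(\Z\,o(\gamma)\alpha_\ell)-\mu_{ab}(0)\big),\qquad Q_{ab}=\sum_\ell c_{ab}(\ell)\,\alpha_\ell^2.\]
Only finitely many terms are nonzero, because there are only finitely many weights at $a$. By monotonicity, $c_{ab}(\ell)$ is positive for $\ell\in D_{ab}$ and zero otherwise. Hence $Q_{ab}$ is a positive semidefinite form on $\ft$ whose null space is the annihilator of the span of $D_{ab}$.

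Let $X\in\ft$ lie in the lattice dual to $\Lambda$, and set
\[L_X=\{\alpha\in\Lambda\mid\alpha(X)=0\},\qquad L_{X,\gamma}=\{\alpha\in\Lambda\mid\alpha(X)\gamma=0\}.\]
We claim that
\begin{equation}\label{Q}
Q_{ab}(X)=\sum_{\gamma\in\Gamma}\big(\mu_{ab}(L_{X,\gamma})-\mu_{ab}(L_X)\big).
\end{equation}
To see this, expand the right-hand side by \eqref{add}, fix a line $\ell$, and put $e=\alpha_\ell(X)$. If $e=0$, then $\ell$ contributes nothing. If $e\ne0$, then $L_X\cap\ell=0$ and $L_{X,\gamma}\cap\ell=\Z\,o(e\gamma)\alpha_\ell$. Multiplication by $e$ maps $\Gamma$ onto itself with fibers of size $e^2$, so $\ell$ contributes $e^2c_{ab}(\ell)$. This proves \eqref{Q}.

Next we show that $Q_{ac}=Q_{bc}$ for all distinct $a,b,c$. If $\mu_{ab}(0)>0$, then $\mu_{ac}=\mu_{bc}$ by (R1), and we are done. Otherwise, let $\ell\in D_{ab}$. If $\alpha_\ell(X)=0$, then all the subgroups in \eqref{Q} contain $\alpha_\ell$, so (R1) gives $Q_{ac}(X)=Q_{bc}(X)$. Hence $\alpha_\ell$ divides $Q_{ac}-Q_{bc}$. By Lemma \ref{three}, this quadratic form has three pairwise non-proportional linear factors, so it is zero.

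It follows that $Q_{ab}$, and with it the span of $D_{ab}$, does not depend on the pair. By \eqref{sum}, every weight at $a$ lies on a line in some $D_{ab}$. These weights span $\Lambda_\Q$ because the action is effective.
\end{proof}

The next lemma is the second place where we need $\dim T\ge5$.

\begin{lemma}\label{all}
If $V\subseteq\Lambda_\Q$ is a subspace of dimension at most one, then every component of $M(V)$ of positive dimension contains $\Omega$.
\end{lemma}

\begin{proof}
Otherwise there are distinct $a,b,c\in\Omega$ with $\mu_{ab}(V)>0=\mu_{ac}(V)$. Choose $\ell_0\in D_{ac}$ and set $V'=V+\ell_0$. The quotient $\Lambda_\Q/V'$ has dimension at least three, and by Lemma \ref{span} it is spanned by the images of the lines in $D_{ac}$. By Theorem \ref{SG}, there are $\ell_1,\ell_2\in D_{ac}$, independent modulo $V'$, such that every line of $D_{ac}$ in $V'+\ell_1+\ell_2$ lies in $V'+\ell_1$ or in $V'+\ell_2$. For $x\in\{b,c\}$ and $U\in\{V,V'\}$, put
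\[\Delta_x(U)=\mu_{ax}(U+\ell_1+\ell_2)-\mu_{ax}(U+\ell_1)-\mu_{ax}(U+\ell_2)+\mu_{ax}(U).\]
By additivity, $\Delta_x(U)$ is the sum of $\mu_{ax}(\ell)-\mu_{ax}(0)$ over the lines $\ell\subseteq U+\ell_1+\ell_2$ that lie in neither $U+\ell_1$ nor $U+\ell_2$. Each such line for $V$ is also such a line for $V'$. Hence $0\le\Delta_x(V)\le\Delta_x(V')$, and $\Delta_c(V')=0$ by the choice of $\ell_1$ and $\ell_2$.

By (R1), $\mu_{ab}$ and $\mu_{ac}$ agree on every subspace that contains $V$ and one of $\ell_0,\ell_1,\ell_2$. This has two consequences. First, $\Delta_b(V')=\Delta_c(V')=0$, and so $\Delta_b(V)=\Delta_c(V)=0$. Second,
\[\Delta_b(V)-\Delta_c(V)=\mu_{ab}(V)-\mu_{ac}(V)>0.\]
These contradict each other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Aplus}]
Let $a\in\Omega$, and let $\ell_1\ne\ell_2$ be lines spanned by weights at $a$. Let $F$, $N_1$, $N_2$, and $R$ be the components through $a$ of $M^T$, $M(\ell_1)$, $M(\ell_2)$, and $M(\ell_1+\ell_2)$. By Lemma \ref{all}, the last three contain $\Omega$, and $\mu(R)\le2$ by (R2).

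If $\dim F>0$, then $F$ contains $\Omega$ as well. Then $N_i$ has the same Euler characteristic as $F$ and larger dimension, so $\mu(N_i)>\mu(F)\ge1$. Additivity gives $\mu(R)\ge3$, which is false. As $a$ was arbitrary, all fixed points are isolated, and $\Omega=M^T$.

Additivity now gives $\mu(N_1)=\mu(N_2)=1$ and $\mu(R)=2$. With $k=\chi(M)-1\ge2$, each $N_i$ has the cohomology of $\CP^k$, and $\dim R=4k$. Hence $T_bR=T_bN_1\oplus T_bN_2$ for every $b\in\Omega$.

Choose $X\in\ft$ with $\alpha_{\ell_1}(X)=0\ne\alpha_{\ell_2}(X)$. Let $e_b$ be the product of the weights of $T_bN_2$, which is defined up to sign. The torus $\ker\alpha_{\ell_1}$ fixes the connected manifold $N_1$, so its representations on the normal spaces of $N_1$ in $R$ are all isomorphic. Therefore $|e_b(X)|$ does not depend on $b$.

Let $u=u_{N_2}$ and $x_b=u|_b(X)$. By Lemma \ref{divide}, these $k+1$ real numbers are distinct. The integration formula of \cite{AB}, applied to the class $\prod_{c\ne b}(u-u|_c)$ of degree $\dim N_2$, gives
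\[\prod_{c\ne b}(x_b-x_c)=\pm\,e_b(X)\int_{N_2}u^k.\]
So $\prod_{c\ne b}|x_b-x_c|$ does not depend on $b$ either. But since $k\ge2$, this product is strictly larger for the smallest of the $x_b$ than for the second smallest. This contradiction completes the proof.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{ProofB}

In this section, $M$, $T$, and $K$ are as in Theorem \ref{B}, and $\kappa>0$ is a lower bound for the sectional curvature. We identify elements of $\ft$ with Killing fields. We write $|\cdot|$ for the length of a tangent vector and $\|\cdot\|$ for a fixed Euclidean norm on $\ft$. Choose a nonzero $X_0\in\ft$ orthogonal to the Lie algebra $\fk$ of $K$, and define
\[f\colon M\times\fk\to\R,\qquad f(p,Z)=|(X_0+Z)(p)|^2.\]
The set $A$ in Theorem \ref{B} is the projection of $f^{-1}(0)$ to $M$.

If $A$ were disconnected, one would expect a mountain pass for $f$, and we will see that the curvature gives two negative directions there. Two difficulties come from points where $K$ has isotropy of positive dimension: $f$ is not proper, and it is constant in the isotropy directions. Lemma \ref{bounded} and a perturbation of $f$ deal with them.

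For $X,Y\in\ft$, the operators $\nabla X$ and $\nabla Y$ are skew-symmetric and $\nabla_XY=\nabla_YX$. Hence
\begin{equation}\label{dG}
d\ip{X,Y}(w)=2\ip{\nabla_wX,Y}.
\end{equation}
At a point $(p,Z)$, write $X=X_0+Z$ and $B=(\nabla X)_p$. The Jacobi equation gives $\frac12\Hess|X|^2(w,w)=|Bw|^2-\ip{R(w,X)X,w}$. For $\zeta=(w,Y)\in T_pM\oplus\fk$, with all vector fields evaluated at $p$, we obtain
\begin{align}
\tfrac12\,df(\zeta)&=\ip{Bw+Y,X},\label{first}\\
\tfrac12\Hess f(\zeta,\zeta)&=|Bw|^2+4\ip{Bw,Y}+|Y|^2-\ip{R(w,X)X,w}\label{second}\\
&=|Bw+Y|^2+2\ip{Bw+Y,Y}-2|Y|^2-\ip{R(w,X)X,w}.\notag
\end{align}
The Hessian is taken in the product metric, and these formulas hold at every point.

\begin{lemma}\label{bounded}
There is a constant $\rho$ such that, for every $p\in M$, the function $f(p,\cdot)$ attains its minimum at some $Z_p\in\fk$ with $\|Z_p\|\le\rho$.
\end{lemma}

\begin{proof}
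By compactness, it suffices to find bounded minimizers along a subsequence of any convergent sequence $p_j\to p$. Write $p_j=\exp_p(v_j)$ with $v_j\to0$, and let $\fh=\{Y\in\fk\mid Y(p)=0\}$. The weights of $\fh$ on $T_pM$ span $\fh^*$. Let $v_j^\alpha$ be the component of $v_j$ in the weight space of $\alpha$.

Choose a basis $\alpha_1,\dots,\alpha_d$ of $\fh^*$ successively, so that $\alpha_l$ maximizes $|v_j^\alpha|$ among the weights $\alpha$ outside the span of $\alpha_1,\dots,\alpha_{l-1}$. Put $s_l=|v_j^{\alpha_l}|$. After passing to a subsequence, the basis is independent of $j$, and each $s_l$ vanishes either for all $j$ or for none. Let $Y_1,\dots,Y_d$ be the dual basis of $\fh$. Extend it to a basis $(Y_l)$ of $\fk$, and put $s_l=1$ for $l>d$.

Let $l\le d$. Every weight $\alpha$ with $\alpha(Y_l)\ne0$ satisfies $|v_j^\alpha|\le s_l$. Deleting these components from $v_j$ yields a zero of $Y_l$ at distance $O(s_l)$ from $p_j$. In particular, $Y_l(p_j)=0$ if $s_l=0$, and we discard such indices. By \eqref{dG}, for each fixed $X\in\ft$, the function $\ip{X,Y_l}$ and its differential vanish at the zeros of $Y_l$. Therefore
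\begin{equation}\label{order}
\ip{X,Y_l}(p_j)=O(s_l^2).
\end{equation}
This holds trivially for $l>d$.

The vectors $Y_l(p_j)/s_l$ are uniformly linearly independent. For $l\le d$, this is because $\fh$ acts linearly in normal coordinates at $p$, where the $\alpha_l$--component of $\sum_{i\le d} c_iY_i(p_j)$ has length $|c_l|s_l$. For $l>d$, the vectors converge to linearly independent vectors at $p$. The inner products between the two groups tend to zero by \eqref{order}. Thus, at $p_j$,
\[\det\big(\ip{Y_l,Y_i}/s_l^2\big)=\det\big(\ip{Y_l,Y_i}/(s_ls_i)\big)\]
is bounded away from zero. A minimizer $\sum c_iY_i$ of $f(p_j,\cdot)$ is obtained by solving
\[\sum_i c_i\,\ip{Y_l,Y_i}/s_l^2=-\ip{Y_l,X_0}/s_l^2\qquad\text{for all }l.\]
All coefficients of this system are bounded by \eqref{order}. By Cramer's rule, the $c_i$ are bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The set $A$ is compact by Lemma \ref{bounded}. Suppose that it is covered by two disjoint open sets $U_1,U_2\subseteq M$, both of which meet it. By the same lemma, there is $m>0$ with $f\ge m$ over the complement of $U_1\cup U_2$. Choose zeros $z_1,z_2$ of $f$ over $U_1,U_2$. Then $f$ reaches the value $m$ on every path from $z_1$ to $z_2$.

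\smallskip\noindent\emph{Step 1: The perturbation.}
Fix $\delta>0$ with $\delta^2<\kappa m/3$, and fix a smooth convex function $\varphi\colon\R\to\R$ with $\varphi(x)=|x|$ for $|x|\ge\delta$. Then $\varphi(x)\geq|x|$ for all $x$. The operator $\sqrt{-1}\,B$ is Hermitian, and we set
\[\psi_0(p,Z)=\tr\varphi(\sqrt{-1}\,B).\]
The trace of a smooth convex function of a Hermitian matrix is smooth and convex. Hence $\psi_0$ is smooth, and it is convex in $Z$. A Killing field is determined by its value and its derivative at any one point, so by compactness there is $\eta>0$ with
\[f+\psi_0\ge2\eta\|Z\|-1.\]
For $0<\eps<1$, define
\[\psi=\psi_0-\eta\sqrt{1+\|Z\|^2},\qquad f_\eps=f+\eps\psi.\]
Then
\begin{equation}\label{proper}
f_\eps\ge(1-\eps)f+\eps(\eta\|Z\|-1-\eta),
\end{equation}
so $f_\eps$ is proper and bounded below.

Since $f$ and $\psi_0$ are convex in $Z$, and since $f(p,Z)\ge f(p,Z_p)$, the derivative of $f_\eps$ at $(p,Z)$ in the direction $(0,Z-Z_p)$ is at least
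\[\eps\big((f+\psi_0)(p,Z)-(f+\psi_0)(p,Z_p)-\eta\|Z-Z_p\|\big)\ge\eps(\eta\|Z\|-C).\]
By Lemma \ref{bounded}, the constant $C$ is independent of $p$ and $\eps$. So the critical points of all the $f_\eps$ lie in one compact set.

\smallskip\noindent\emph{Step 2: The mountain pass.}
Let $\eps$ be small. Then $f_\eps(z_i)<m/4$, and by \eqref{proper}, $f_\eps$ exceeds $3m/4$ somewhere on every path from $z_1$ to $z_2$. We claim that $f_\eps$ has a critical point $(p_\eps,Z_\eps)$ with $f_\eps\ge m/3$ at which the Hessian has at most one negative eigenvalue.

If not, a compactly supported, $C^2$--small perturbation of $f_\eps$ is a Morse function for which $m/2$ is a regular value and all critical points above $m/2$ have index at least two. The connected manifold $M\times\fk$ is then obtained, up to homotopy, from the sublevel set at $m/2$ by attaching cells of dimension at least two. So this sublevel set is connected. This is impossible, because $z_1$ and $z_2$ lie in different components of it.

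Along a sequence $\eps\to0$, the points $(p_\eps,Z_\eps)$ converge to a point $(p,Z)$ with $f(p,Z)\ge m/3$. Let $X$ and $B$ refer to this limit, and let $X_\eps$ and $B_\eps$ refer to $(p_\eps,Z_\eps)$.

\smallskip\noindent\emph{Step 3: The isotropy directions.}
Let $\fh=\{Y\in\fk\mid Y(p)=0\}$. We show that, at $(p,Z)$,
\begin{equation}\label{concave}
\Hess\psi\big((0,Y),(0,Y)\big)<0\qquad\text{for all nonzero }Y\in\fh.
\end{equation}
The operators $(\nabla Y)_p$ with $Y\in\fh$ generate the isotropy action on $T_pM$. They commute with $B$ and annihilate $X(p)$. Let $\nu$ be the orthogonal complement of their common kernel. It is invariant under $B$ and orthogonal to $X(p)$.

Let $\nu'\subseteq\nu$ be the sum of the eigenspaces of $-B^2|_\nu$ with eigenvalue at most $\delta^2$. For nonzero $w\in\nu'$, formula \eqref{second} gives
\[\tfrac12\Hess f\big((w,0),(w,0)\big)\le(\delta^2-\kappa m/3)|w|^2<0.\]
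The space $\nu'$ is a representation of a torus without nonzero fixed vectors, so its dimension is even. If it were nonzero, then $\Hess f_\eps$ would have two negative eigenvalues at $(p_\eps,Z_\eps)$ for small $\eps$. Hence $\nu'=0$.

Now let $Y\in\fh$. On $\nu^\perp$, the operator $\sqrt{-1}\,(B+t\nabla Y)$ does not depend on $t$. On $\nu$, its eigenvalues are affine functions of $t$, because $B$ and $\nabla Y$ commute, and they lie outside $[-\delta,\delta]$ at $t=0$. Thus $\psi_0(p,Z+tY)$ is affine for $t$ near $0$. Since $\sqrt{1+\|Z\|^2}$ has positive definite Hessian on $\fk$, \eqref{concave} follows.

\smallskip\noindent\emph{Step 4: The contradiction.}
At $(p_\eps,Z_\eps)$, consider the space
\[W_\eps=\{(w,Y)\in T_{p_\eps}M\oplus\fk\mid w\perp X_\eps(p_\eps),\ \ B_\eps w+Y(p_\eps)\in\R X_\eps(p_\eps)\}.\]
It is cut out by $\dim M$ linear equations, so $\dim W_\eps\ge\dim\fk\ge2$. By Step 2, it contains a unit vector $\zeta_\eps=(w_\eps,Y_\eps)$ with $\Hess f_\eps(\zeta_\eps,\zeta_\eps)\ge0$.

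At this critical point, $df=-\eps\,d\psi=O(\eps)$, and $|X_\eps(p_\eps)|^2\ge m/4$ for small $\eps$. Write $B_\eps w_\eps+Y_\eps(p_\eps)=c_\eps X_\eps(p_\eps)$. Applying \eqref{first} to $\zeta_\eps$ and to $(0,Y_\eps)$ shows that $c_\eps$ and $\ip{X_\eps,Y_\eps}(p_\eps)$ are both $O(\eps)$. The first two terms in the last line of \eqref{second} are therefore $O(\eps^2)$, and
\[0\le\Hess f_\eps(\zeta_\eps,\zeta_\eps)\le-4|Y_\eps(p_\eps)|^2-\frac{\kappa m}{2}|w_\eps|^2+\eps\Hess\psi(\zeta_\eps,\zeta_\eps)+O(\eps^2).\]
It follows that $w_\eps\to0$ and $Y_\eps(p_\eps)\to0$. A subsequence of the $\zeta_\eps$ thus converges to $(0,Y)$ for some unit vector $Y\in\fh$. Dropping the two non-positive terms and dividing by $\eps$, we find $\Hess\psi((0,Y),(0,Y))\ge0$ in the limit. This contradicts \eqref{concave}.
\end{proof}

\section{Proof of Corollary \ref{C}}\label{ProofC}

\begin{proof}[Proof of Corollary \ref{C}]
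Theorem \ref{A} gives $2\le\chi(M)\le\frac n2+1$. For a product, $\chi(M)=\chi(N)^k$. The lower bound forces $|\chi(N)|\ge2$, and the upper bound then gives $2^k\le\frac n2+1$. For a connected sum, $\chi(M)=2+k(\chi(N)-2)$. The lower bound forces $\chi(N)\ge3$, and the upper bound gives $k\le\frac n2-1$.
\end{proof}

\begin{rem}
Rank five is optimal for the list of values in Theorem \ref{A}. For the inequality $\chi(M)\le\frac n2+1$ alone, we do not determine the optimal rank. It fails in rank two, since Wallach's $\mathrm{SU}(3)/T^2$ has $n=\chi=6$, and our proof leaves ranks three and four open.

Proposition \ref{additive} does give the inequality in any rank when all faces of rank at most two are standard. This applies, for instance, to $T^3$--actions with isolated fixed points at which any three weights are linearly independent. The faces in question then have dimension at most four, and those of dimension four are standard by Hsiang--Kleiner \cite{HK}.
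\end{rem}

\end{document}
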